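# Stable isomorphism and cancellation for smooth affine surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over ℂ. A *surface* is a smooth irreducible affine surface. It is *rigid* if it has no nontrivial 𝔾ₐ-action. Two surfaces are *stably isomorphic* if X×𝔸ᴺ ≅ Y×𝔸ᴺ for some N. If this always forces Y ≅ X, then X is a *Zariski factor*.

### Previous results

- Surfaces of logarithmic Kodaira dimension κ̄ ≥ 0 are Zariski factors (Iitaka–Fujita [IF]). All other surfaces carry an 𝔸¹-fibration (Miyanishi–Sugie [MS]).
- If X is rigid, then X×𝔸¹ ≅ Y×𝔸¹ implies X ≅ Y (Bandman–Makar-Limanov [BML]).
- Dubouloz [D1] proved that complements of cuspidal hyperplane sections of smooth cubic surfaces are rigid, have moduli, and all have the same 𝔸²-cylinder. He conjectured that every surface with κ̄ = −∞, other than a line bundle over a curve, fails 𝔸²-cancellation.
- Flenner–Kaliman–Zaidenberg [FKZ] and Dubouloz [D2] settled cancellation for surfaces fibred over an *affine* curve; see (Q4) below. (This hypothesis appears in the cancellation theorem of [D2], though not in its abstract.) They also classify 𝔸¹-cylinders up to isomorphism *over the given affine curve*, in [FKZ] when the fibres are reduced.

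To my knowledge, two problems remained open: classifying cylinders when isomorphisms need not respect a fibration, and deciding cancellation for fibrations over complete curves.

### New results

Call X *of cyclic type* if it contains an open subset 𝔾ₘ×𝔸¹ and has only constant units. Every surface containing 𝔸² as an open subset is of this type. Let t be the coordinate on 𝔾ₘ, and let d ≥ 1 be the greatest common divisor of the coefficients of div t on X. Then π₁(X) = ℤ/d and Pic X ≅ ℤⁿ ⊕ ℤ/d. The torsion subgroup is generated by
$$\tau_X=\left[\tfrac1d\operatorname{div}t\right].$$

**Theorem A.** *Two surfaces X, Y of cyclic type are stably isomorphic if and only if there is an isomorphism φ: Pic X → Pic Y with*
$$\varphi(K_X)=K_Y,\qquad \varphi(\tau_X)=\pm\tau_Y .$$
*If they are simply connected, this is also equivalent to X×𝔸² ≅ Y×𝔸².*

In the simply connected case, X×𝔸² is therefore determined by two integers: the rank of Pic X and the divisibility of K_X. Dubouloz's surfaces all have rank 6 and K_X = 0.

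**Corollary 1.** *Let V be a smooth del Pezzo surface obtained by blowing up n points of ℙ², where 1 ≤ n ≤ 8. Let Γ be an irreducible cuspidal anticanonical curve on V. Then*
$$(V\setminus\Gamma)\times\mathbb A^2\cong\{xy=z^{n+1}-1\}\times\mathbb A^2 .$$
*In particular, Dubouloz's fourfold is {xy = z⁷−1}×𝔸².*

**Theorem B.** *For any surface X, the following are equivalent.*

1. *X is a Zariski factor.*
2. *X×𝔸² ≅ Y×𝔸² implies X ≅ Y.*
3. *Either κ̄(X) ≥ 0, or X is a line bundle over an affine curve, or X ≅ Sym²(C∖{o}) for an elliptic curve (C,o).*

Thus Dubouloz's conjecture holds with exactly one family of exceptions. Together with [BML], Theorem B determines all rigid surfaces that behave like his cubic surfaces.

**Corollary 2.** *Let X be a rigid surface with κ̄ = −∞, not of the form Sym²(C∖{o}) with C elliptic. Then there is a surface Y with X×𝔸¹ ≇ Y×𝔸¹ and X×𝔸² ≅ Y×𝔸².*

Theorem A, Proposition 3 below and [IF] give the stable classification of all surfaces outside one class. That class consists of fibrations over ℙ¹ whose minimal fibre multiplicities form a platonic triple. I do not classify these, although Theorem B covers them. I also do not know whether N = 2 always suffices in Theorem A when d > 1.

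## 2. Bases and links

We use the following published results.

- **(Q1)** [Mi, Ch. 3, §1] The generic fibre of an 𝔸¹-fibration on a surface is the affine line. Every closed fibre is supported on a disjoint union of affine lines.
- **(Q2)** [Mu] On a birationally ruled surface, vector bundles are determined by rank and determinant.
- **(Q3)** Let W → T be a flat morphism of smooth affine varieties whose scheme-theoretic fibres are all affine r-spaces over the residue fields. Then W×𝔸ᴺ is a vector bundle over T for some N [As, Cor. 3.5]. If r = 1, then W itself is a line bundle over T [KM].
- **(Q4)** [FKZ] Let X be 𝔸¹-fibred over an affine curve. If X is a line bundle over an affine curve, it is a Zariski factor. Otherwise there is Y ≇ X with X×𝔸¹ ≅ Y×𝔸¹.

A *fibration* on a smooth affine variety T is a morphism f: T → C to a smooth projective curve, not necessarily surjective, such that:

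- the generic fibre is an affine space over ℂ(C);
- each closed fibre, with its reduced structure, is a disjoint union of affine spaces.

Its *base* B is the set of components of closed fibres, together with their multiplicities and the map B → C. An isomorphism of bases is an isomorphism of curves with a compatible bijection preserving multiplicities. This is a combinatorial form of the algebraic spaces in [D1, D2].

The group Pic T is the free abelian group on B modulo pullbacks of principal divisors of C. We also denote it by Pic B.

A *link of rank r* between 𝔸¹-fibred surfaces X and Y is an isomorphism between total spaces of rank r vector bundles on them. It induces an isomorphism Pic X → Pic Y. Composites of such isomorphisms are *admissible*. They are *1-admissible* if all the links have rank 1.

The next two lemmas extend the argument of [D1], which combines Danielewski's fibre product trick with (Q2).

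**Lemma 1.** *If φ: Pic X → Pic Y is admissible and φ(K_X) = K_Y, then X and Y are stably isomorphic. If φ is moreover 1-admissible, then X×𝔸² ≅ Y×𝔸².*

*Proof.* After adding trivial summands, all links have the same rank r. For κ ∈ Pic X, let Z(X,κ) be the total space of the bundle of rank r+1 and determinant K_X − κ. It is unique by (Q2), and its canonical class is κ.

Let E be the common total space of one link, inducing ψ: Pic X → Pic X′. A line bundle over E is a bundle of rank r+1 over both X and X′. The canonical class of its total space can be any element of Pic E. Hence Z(X,κ) ≅ Z(X′,ψκ) for every κ.

Compose these isomorphisms, starting from Z(X,K_X) = X×𝔸^{r+1}. ∎

**Lemma 2.**

(a) *An isomorphism between the bases of two fibred surfaces induces a 1-admissible isomorphism of Picard groups.*

(b) *Let X, X′ be fibred surfaces and T a vector bundle over X. If some fibration on T has the same base as X′, then there is a link between X and X′.*

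*Proof.* Let T, T′ → C be fibrations with the same base. Write T_b and T′_b for corresponding fibre components. The product T×_C T′ is affine, and it is integral because it is flat over C with integral generic fibre. Let N be its normalization.

Suppose b has multiplicity m. Analytically near a point of T_b×T′_b, the product has equation ξᵐ = ξ′ᵐ, where ξ and ξ′ are coordinates defining T_b and T′_b. So N is locally the disjoint union of the m smooth sheets ξ′ = ζξ, with ζᵐ = 1. The reduced preimage of T_b×T′_b is thus a finite étale cover of an affine space, so it consists of m copies of that space.

Keep one copy for each b, and delete all other connected components of the closed fibres of N → C. Only finitely many components are deleted, and each supports an effective Cartier divisor. The remaining variety W is therefore affine.

By the local description, W → T and W → T′ are smooth. The preimages of T_b and T′_b both equal the chosen copy of T_b×T′_b. Over the generic point of C, the two projections are base changes of affine spaces. Hence (Q3) applies to both.

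For (a), W is a line bundle over both surfaces, and corresponding fibre components have the same pullback. For (b), take T′ = X′. Then W is a line bundle over T, hence a vector bundle over X, and some W×𝔸ᵏ is a vector bundle over X′. ∎

For a fibration f: X → C on a surface, let m_c be the least multiplicity of a component over c, with m_c = ∞ for an empty fibre. Put
$$e(f)=2g(C)-2+\sum_c\left(1-\frac1{m_c}\right).$$

**Proposition 3.** *Suppose e(f) ≥ 0. A surface Y is stably isomorphic to X if and only if it has a fibration whose base is isomorphic to that of f, by an isomorphism matching the canonical classes. In that case X×𝔸² ≅ Y×𝔸².*

*Proof.* Sufficiency and the last assertion follow from Lemmas 1 and 2.

For necessity, suppose a morphism 𝔸¹ → X induces a map ℙ¹ → C of degree k ≥ 1. Each c has at most k/m_c preimages in 𝔸¹. The Hurwitz formula then gives −2 ≥ k·e(f) − 1, which is impossible. So f is constant on every image of an affine space.

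Now let X×𝔸ᴺ ≅ Y×𝔸ᴺ. By [IF] and [MS], Y has a fibration f′. The general fibres of f′ on the common cylinder are affine spaces, so f factors through f′. Since the general fibres of f are irreducible, the two fibrations agree up to an isomorphism of curves. Their bases and canonical classes therefore agree. ∎

If e(f) < 0, then C = ℙ¹ and there are two possibilities. Either at most two m_c exceed 1, and X is of cyclic type, or exactly three do, and they form a platonic triple.

## 3. Changing the fibration on a surface

Divisorial valuations are normalized to have value group ℤ. Such a valuation is *at infinity* on X if it is negative on some regular function. The next construction is an iterated form of Fujita's half-point attachment.

**Lemma 4.** *Let ν₁,…,νₙ be divisorial valuations at infinity on a surface X, not necessarily distinct. Let 𝒢 be a finite set of nonzero rational functions. Then X is open in a smooth affine surface*
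$$X'=X\sqcup\ell_1\sqcup\dots\sqcup\ell_n,\qquad \ell_i\cong\mathbb A^1,$$
*such that div g = νᵢ(g)ℓᵢ in a neighbourhood of ℓᵢ, for every g ∈ 𝒢.*

*Proof.* Choose a smooth completion V of X in which each νᵢ is given by a component Eᵢ of the boundary D. The divisor D is connected because X is affine. Take a general very ample curve Γ meeting each Eᵢ transversally in more than n points. Choose distinct points qᵢ ∈ Γ∩Eᵢ. By generality, qᵢ lies on no other component of D or of any div g.

Blow up N times over each qᵢ, always at the point on the proper transform of Γ. Let D′ be the reduced total transform of D with the n last exceptional curves omitted, and let X′ be its complement. Then D′ is connected, and X′ has all the stated properties except possibly affineness.

Choose nonzero generators h_j of the ideal of Γ∩X, adding elements so that two of them are algebraically independent. In local coordinates at qᵢ with Eᵢ = {ξ=0} and Γ = {η=0}, each h_j is ξ^{−k}η times a regular function, for a fixed k. So for N > k, all h_j are regular on X′ and vanish on every ℓᵢ.

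A complete irreducible curve in X′ must meet some ℓᵢ, so all h_j vanish on it. It is then the proper transform of Γ. But that curve meets D′. Hence every curve of the completion meets D′.

The polar divisors of two algebraically independent h_j are nef, are supported in D′, and have positive intersection number. Their sum A is therefore nef and positive on some component of D′. Replace A by
$$kA+\sum_{A\cdot D_i'>0}D'_i,\qquad k\gg0 .$$
This divisor is nef, and it is positive on the components in the sum and on their neighbours. Since D′ is connected, repetition gives an effective divisor with support D′ that is positive on every component of D′. It is ample by the Nakai–Moishezon criterion. Thus X′ is affine. ∎

### Bases of cyclic type

Fix a coordinate t on ℙ¹. A *type* is a pair p = (c,k) with c ∈ ℙ¹ and k ≥ 1. Its *order* a(p) is k if c = 0, is −k if c = ∞, and is 0 otherwise. A nonzero integer also denotes the unique type of that order.

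Let [p₀,…,pₙ] be the base with one element of multiplicity 1 over each point of 𝔾ₘ, and with additional elements ℓ₀,…,ℓₙ whose positions and multiplicities are given by p₀,…,pₙ. Writing aᵢ = a(pᵢ), we have
$$\operatorname{Pic}[p_0,\dots,p_n]=\Big(\bigoplus_i\mathbb Z\ell_i\Big)\Big/\Big\langle\sum_i a_i\ell_i\Big\rangle .$$

Every surface X of cyclic type has such a base, with d = gcd(aᵢ). Indeed, the lines {c}×𝔸¹ are closed in X because X is affine. Hence t has no indeterminacy point and extends to a fibration X → ℙ¹.

For m ≥ 1, let μₘ act on
$$D_m=\{xy=z^m-1\}\quad\text{by}\quad \zeta(x,y,z)=(\zeta x,\zeta^{-1}y,\zeta z).$$
The action is free. Put Sₘ = Dₘ/μₘ. The functions u = xᵐ and v = yᵐ are two fibrations on Sₘ, each with base [m]. With w = z/x, we have
$$\mathbb C(S_m)=\mathbb C(u,w),\qquad z^m=uw^m,\qquad v=(z^m-1)^m/u. \tag{1}$$

A valuation has *u-type* (c,k) if it restricts to k·ord_c on ℂ(u). Define its *v-type* similarly. Call p′ a *partner* of p if some divisorial valuation at infinity on Sₘ has u-type p and v-type p′.

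Suppose p′ᵢ is a partner of pᵢ for 1 ≤ i ≤ n. Apply Lemma 4, taking for 𝒢 the relevant local parameters in ℂ(u) and ℂ(v). We get one surface on which both u and v are fibrations. By Lemma 2(a), this gives a 1-admissible isomorphism
$$\operatorname{Pic}[m,p_1,\dots,p_n]\longrightarrow\operatorname{Pic}[m,p'_1,\dots,p'_n]. \tag{2}$$
It fixes ℓ₁,…,ℓₙ. It sends ℓ₀ to −ℓ₀ modulo these classes, because on Sₘ the divisor of xy is the sum of the two lines {u=0} and {v=0}.

**Proposition 5.** *Every base [m,p₁,…,pₙ] comes from a surface. Suppose that p₁ and q have orders a and b, and that either*
$$a\equiv b \pmod{m\gcd(m,a)}\qquad\text{or}\qquad a\equiv b\equiv0\pmod m .$$
*Then there is a 1-admissible isomorphism*
$$\operatorname{Pic}[m,p_1,p_2,\dots,p_n]\to\operatorname{Pic}[m,q,p_2,\dots,p_n]$$
*that fixes ℓ₁,…,ℓₙ and fixes ℓ₀ modulo them.*

*Proof.* On a rational function field ℂ(α,β), any nonzero pair of integers occurs as (ν(α),ν(β)) for a divisorial valuation ν. To see this, make a monomial change of variables so that the pair is (h,0) with h > 0. Then take the monomial valuation with weights (h,1) in (α,β−1).

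Let p = (c,k) have order a, and let π ∈ ℂ(u) be u−c, or 1/u if c = ∞. Formula (1) gives the following partners of p.

1. **me−a, whenever e < 0, e ≡ a mod m and me ≠ a.** Take ν(π) = k and ν(w) = (e−a)/m. Then ν(zᵐ) = e.
2. **−a, if a ≠ 0.** Take ν(π) = k and ν(w) large.
3. **me−a for every e > 0, if a < 0 and m divides a.** Take ν(w) = −a/m and ν(zᵐ−1) = e.

In each case one of zᵐ, u, v has a pole, so ν is at infinity. In particular every type has a partner, which proves the first assertion.

Consider the equivalence relation on types generated by having a common partner. By (i.e., item) 1, all sufficiently negative integers congruent to (m−1)a modulo m² are partners of p. So types whose orders are congruent modulo m² are equivalent.

By items 1 and 2, p is equivalent to a type of order congruent to (1−m)a modulo m². Since (1−m)ʲ ≡ 1−jm mod m², iteration gives all types of order congruent to a modulo m·gcd(m,a).

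By item 3, any two negative multiples of m have a common partner. Hence all types of order divisible by m are equivalent.

Thus p₁ and q are equivalent. For each step of the equivalence, apply one map (2) followed by the inverse of another, using fixed partners for p₂,…,pₙ. ∎

## 4. A move in higher dimension

This section and the next are needed only when d > 1.

**Proposition 6.** *Let m ≥ 2, and let bᵢ be nonzero integers with bᵢ ≡ a(pᵢ) mod m. Then there is a link between surfaces with bases [m,p₁,…,pₙ] and [m,b₁,…,bₙ].*

*Proof.* **Step 1: a second fibration on a vector bundle over Sₘ.**

Let T̃ = Dₘ×𝔸^{m+2}, with additional coordinates (w_ρ)_{ρ∈μₘ}, η, θ. Let ζ ∈ μₘ move the entry w_ρ to position ζρ, multiply η by ζ⁻¹, and fix θ. Then T° = T̃/μₘ is a vector bundle over Sₘ.

Let e_ρ(z) be the Lagrange interpolation polynomials for the nodes μₘ. Put
$$s=\sum_\rho w_\rho e_\rho(z)+x\eta,\qquad P(S)=\prod_\rho(S-w_\rho),$$
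and let Δ be the discriminant of P. Both s and Δ are invariant. The function P(s) vanishes on the reduced divisor x = 0. Hence P(s) = xy₁ for a regular function y₁ of weight −1.

Where Δ ≠ 0, let Q be the polynomial of degree less than m with Q(w_ρ) = ρ. In the same way, z − Q(s) = xη₁ with η₁ regular there and invariant. We claim that
$$\mathcal O(\tilde T)[\Delta^{-1}]=\mathbb C[(w_\rho),\Delta^{-1},\theta,\eta_1][x,y_1,s]/(xy_1-P(s)).$$
The subring generated by the listed functions contains z = Q(s)+xη₁. The polynomials Q(S)ᵐ−1 and S−Σw_ρe_ρ(Q(S)) are divisible by P(S). So zᵐ−1 and s−Σw_ρe_ρ(z) are divisible by x in this subring, which therefore contains y and η. Comparing dimensions shows that there is no further relation.

In these coordinates,
$$\partial=y_1^m\,\partial_s+y_1^{m-1}P'(s)\,\partial_x$$
is an invariant locally nilpotent derivation that kills θ and Δ. For large N, the derivation θΔᴺ∂ preserves 𝒪(T̃). Its exponential descends to an automorphism of T°, which carries u to
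$$u'=u\,\big(P(s')/P(s)\big)^m,\qquad s'=s+\theta\Delta^Ny_1^m .$$
Thus u′ is a fibration on T° with base [m].

**Step 2: a rational section.**

Let F = ℂ(Sₘ), and let β generate the extension ℂ(Dₘ)/F. Define a rational section σ of T° → Sₘ as follows. Put w₁ = 1/(1−β), and take its conjugates as the other w_ρ. Then ΔP(0) ≠ 0, so we can solve for η and θ to get s = 0 and s′ = 1. Since P(1)/P(0) = Norm(β),
$$u'\circ\sigma=u\cdot\operatorname{Norm}(\beta)^m .$$

Attach lines of u-types p₁,…,pₙ to Sₘ as in §3. Let ν₁,…,νₙ be their valuations, which are distinct and at infinity on Sₘ. In the normalized cover xᵐ = u, the reduced preimage of each attached line is étale over that line. Since 𝔸¹ is simply connected, every extension of νᵢ to ℂ(Dₘ) has residue degree 1.

By weak approximation, we can therefore choose β with arbitrary prescribed values νᵢ(Norm β). Adding a suitable F-multiple of x that is small at all these valuations ensures that β generates the extension. So we may assume that νᵢ(u′∘σ) = bᵢ for all i.

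**Step 3: extending the bundle.**

Over some open set {h ≠ 0} ⊂ Sₘ, choose affine-linear fibre coordinates ξ on T° centred at σ. Write u′ = Σ g_I ξ^I, so that g₀ = u′∘σ. Choose ϖᵢ ∈ F with νᵢ(ϖᵢ) = 1.

Apply Lemma 4 to Sₘ and the νᵢ. Take 𝒢 to contain h, the ϖᵢ, the nonzero g_I, and the local parameters in ℂ(u) for the pᵢ. We obtain a surface X on which u has base [m,p₁,…,pₙ].

Extend T° across each ℓᵢ by using ξ/ϖᵢᴹ as fibre coordinates. This gives an affine-linear bundle T → X, which is a vector bundle because X is affine. For large M, over a neighbourhood of ℓᵢ,
$$u'=g_0\,(1+\varpi_i r_i)\quad\text{with } r_i\text{ regular}.$$
So near the affine space T|_{ℓᵢ}, the function u′ is a unit times ϖᵢ^{bᵢ}. Hence u′ is a fibration on T with base [m,b₁,…,bₙ]. Lemma 2(b) finishes the proof. ∎

## 5. Invariance of ±τ

**Proposition 7.** *A link between surfaces of cyclic type sends τ to ±τ, for any choices of the open subsets 𝔾ₘ×𝔸¹.*

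The proof combines Reidemeister torsion with Galois conjugation. We first recall the torsion in the form needed.

Let Z be a locally compact semialgebraic set with a unitary local system 𝓛 of rank one. A semialgebraic triangulation partitions Z into finitely many open simplices. Its cochain complex computes H_c^*(Z,𝓛), and unit flat sections over the simplices give a basis. This basis defines a norm on
$$\lambda(Z)=\bigotimes_j\big(\det H^j_c(Z,\mathcal L)\big)^{(-1)^j}.$$
The norm has the following properties; see [Mil, Theorems 3.2 and 5.2] for the underlying algebra.

- If Z′ is a closed union of simplices, then λ(Z) ≅ λ(Z∖Z′)⊗λ(Z′) is an isometry.
- If Z is homeomorphic to ℝᵏ, the integral generator, tensored with a unit section, has norm 1. Indeed, the complex is then defined over ℤ and has free cohomology.
- The norm is independent of the triangulation. Any two triangulations have a common semialgebraic refinement [BCR, Theorem 9.2.1]. Filter the refined complex by the coarse skeleta and apply the first two properties.

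Suppose Z = 𝔾ₘ×𝔸ᵏ and 𝓛 has monodromy ω ≠ 1. Then Z is a union of two cells, and the coboundary has absolute value |ω−1|. So H_c^* vanishes, and 1 ∈ λ(Z) has norm |ω−1|^ε for a fixed sign ε = ±1.

*Proof of Proposition 7.* We may assume d > 1. Let E be the common total space of the link. By (Q2), the two surfaces give decompositions
$$E=U\sqcup L_0\sqcup\dots\sqcup L_n=U'\sqcup L'_0\sqcup\dots\sqcup L'_n ,$$
with U ≅ U′ ≅ 𝔾ₘ×𝔸ᵏ and closed divisors Lᵢ ≅ L′ᵢ ≅ 𝔸ᵏ. Let t and t′ be the two 𝔾ₘ-coordinates, and write τ′ = rτ with r ∈ (ℤ/d)^×.

Since units on E are constant, t′/tʳ is a d-th power. Hence t^{1/d} and t′^{1/d} define the same connected étale cyclic cover Ẽ → E. Its group G acts on them by faithful characters ψ and ψʳ. The monodromies γ, γ′ ∈ G of the positive loops in U and U′ satisfy
$$\psi(\gamma)=\psi(\gamma')^r=e^{2\pi i/d}. \tag{3}$$
In particular γ = γ′ʳ.

Choose lifts L̃ᵢ and L̃′ᵢ of the divisors. The preimage of U has trivial Picard group, so
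$$[\tilde L'_j]=\sum_iM_{ji}[\tilde L_i]\quad\text{in }\operatorname{Pic}\tilde E$$
for some square matrix M over ℤ[G].

Fix a faithful character χ of G, and let 𝓛 be the associated local system. The only nonzero group H_c^j(E,𝓛) is
$$H_c^{2k}(E,\mathcal L)\cong\bigoplus_i H_c^{2k}(L_i,\mathcal L).$$
View it as an eigenspace in H_c^{2k}(Ẽ,ℂ). Integration over the L̃ᵢ gives coordinates on it, and so does integration over the L̃′ᵢ. These integrals depend only on divisor classes. So the transition matrix is χ(M), up to complex conjugation. Computing the norm on λ(E) from both decompositions gives
$$|\det\chi(M)|=\left(\frac{|\chi(\gamma')^r-1|}{|\chi(\gamma')-1|}\right)^{\varepsilon}. \tag{4}$$

Now conjugate all the algebraic data by σ ∈ Aut(ℂ), keeping the character χ of the abstract group G fixed. The matrix M and the class r are unchanged, while ψ becomes σ∘ψ. By (3), γ′ runs through all generators of G as σ varies.

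By (4), the ratio |ζʳ−1|/|ζ−1| is therefore the same for all primitive d-th roots of unity ζ. The product of these ratios is 1, so each equals 1. Taking ζ = e^{2πi/d} gives r ≡ ±1 mod d. ∎

## 6. Proof of Theorem A

A stable isomorphism is a link that preserves canonical classes. Necessity therefore follows from Proposition 7. For sufficiency, we reduce to a normal form and then realize its symmetries.

**Normal form.** We claim that any base [p₀,…,pₙ] with gcd(aᵢ) = d is admissibly related to
$$B_{d,n}=[d,(1,1),(2,1),\dots,(n,1)],$$
and 1-admissibly related to it if d = 1.

Any entry of nonzero order can serve as the first entry in Propositions 5 and 6, after reordering and possibly replacing t by 1/t. It suffices to produce an entry of order ±d, since Proposition 5 then adjusts all the others.

Suppose d = 1. We may assume n ≥ 1 and a₀ ≠ 0. If a prime p divides both a₀ and a₁, choose i with p ∤ aᵢ. By Proposition 5 we may replace a₁ by a₁+kaᵢ², where k is the product of the other primes dividing a₀. This removes the common prime p and introduces no new one. So we can make a₀ and a₁ coprime. For coprime orders, Proposition 5 permits every step of the Euclidean algorithm, which ends at an order ±1.

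For general d, let m be the least nonzero |aᵢ|, and make it the first entry. If m ≠ d, use Proposition 6 to replace the other orders by their residues in {1,…,m}. This preserves the gcd and lowers the minimum. Induction proves the claim.

**Symmetries.** We have Pic B_{d,n} = ⟨τ⟩ ⊕ ℤℓ₁ ⊕ … ⊕ ℤℓₙ. Proposition 5 identifies this group 1-admissibly with the Picard group of any base [d,p₁,…,pₙ] whose orders are all divisible by d. The identification fixes ℓ₁,…,ℓₙ. It also fixes τ, which is the unique torsion class congruent to ℓ₀ modulo them.

We apply Lemma 2(a) to three automorphisms of such bases. In each case, the entries not mentioned have order 0 and lie over other points.

- Take pᵢ = (1,1), and exchange the two elements over 1. This gives ℓᵢ ↦ −ℓᵢ.
- Take pᵢ = pⱼ = (1,1), and exchange ℓᵢ with the third element over 1. This gives ℓᵢ ↦ −ℓᵢ−ℓⱼ.
- Take pᵢ = (0,d), and exchange ℓᵢ with ℓ₀. This gives ℓᵢ ↦ τ−ℓᵢ.

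Each map fixes τ and the other free generators. Together they generate all automorphisms fixing τ. A single map (2), followed by a return to B_{d,n}, sends τ to −τ. Hence every automorphism of Pic B_{d,n} preserving ±τ is 1-admissible.

**Conclusion.** Let φ be as in the theorem. Then X and Y have the same d and n. Let α and β be the admissible isomorphisms from Pic X and Pic Y to Pic B_{d,n} constructed above. All intermediate surfaces are of cyclic type, so α and β preserve ±τ by Proposition 7.

Thus βφα⁻¹ is 1-admissible. It follows that φ is admissible, and 1-admissible when d = 1. Lemma 1 completes the proof. ∎

*Proof of Corollary 1.* The image of Γ in ℙ² is a cuspidal cubic through the n points, say y²z = x³. The complement of this cubic and the line y = 0 is {z ≠ x³} ⊂ 𝔸², which is 𝔾ₘ×𝔸¹.

Since Γ is irreducible, V∖Γ has only constant units. Its canonical class is zero, and its Picard group is Pic V/ℤK_V ≅ ℤⁿ, so d = 1. The surface xy = z^{n+1}−1 has base [1,…,1] with n+1 entries and has the same invariants. Apply Theorem A. ∎

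**Example: τ cannot be omitted.** For q prime to m, let S_{m,q} be the quotient of Dₘ by μₘ acting with weights (1,−1,q). The invariant form x^{−q−1}dx∧dz shows that K = −qτ in Pic = ℤ/m. So the pairs (Pic,K) are isomorphic for all q. By Theorem A, however, S_{m,q} and S_{m,q′} are stably isomorphic exactly when q′ ≡ ±q mod m.

## 7. Proof of Theorem B

The implication (1) ⇒ (2) is trivial.

### (3) implies (1)

By [IF] and (Q4), only X = Sym²(C∖{o}) needs proof. The sum map Sym²C → C is a ℙ¹-bundle. The surface X is the complement of the section formed by the divisors containing o, which has self-intersection 1. So X is a torsor under a line bundle L of degree −1 on C. The torsor is nontrivial because X is affine.

We have h¹(L) = 1, and translations act transitively on Pic⁻¹(C). Hence every nontrivial torsor under a line bundle of degree −1 on C is isomorphic to X.

By Proposition 3, a surface Y stably isomorphic to X is fibred over C with all fibres reduced and irreducible, and with the same canonical class. It is thus an 𝔸¹-bundle, that is, a torsor under a line bundle L′. Since K_Y is the pullback of K_C − L′, we get deg L′ = −1. The torsor is nontrivial because Y is affine. So Y ≅ X.

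This X has a unique 𝔸¹-fibration, and its base is complete. It is therefore not a line bundle over a curve, and it is a counterexample to the conjecture of [D1].

### (2) implies (3)

Assume (2) and κ̄(X) = −∞. Let f: X → C be a fibration. By (Q4), we may assume f is surjective. Let g be the genus of C, and let Σ be the set of points whose fibre is reducible or nonreduced.

**Step 1: the case g = 0, |Σ| ≤ 2 is impossible.**

Here the base is [m,p₁,…,pₙ] with n ≥ 1. By Proposition 5, we can add multiples of m² to make all orders positive. This gives a surface Y fibred over 𝔸¹ and a 1-admissible isomorphism φ: Pic X → Pic Y.

Blow up a point on a fibre component ℓ of Y and delete the proper transform of ℓ. The result is affine, since the deleted curve is relatively ample. It has the same base, and its canonical class is K_Y+ℓ. Every fibre is principal, so the fibre components generate Pic Y as a monoid. We can therefore arrange that K_Y = φ(K_X). Then X×𝔸² ≅ Y×𝔸² by Lemma 1.

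The surface Y is rational and Pic Y ≠ 0, so it is not a line bundle over an affine curve. By (Q4), some Y′ ≇ Y has the same cylinder as Y. One of Y, Y′ is not isomorphic to X, contradicting (2).

From now on, g ≥ 1 or |Σ| ≥ 3.

**Step 2: local automorphisms.**

Write F = ℂ(C), and let Spec F[y] be the generic fibre. Let R_c ⊂ F[y] be the coordinate ring of X×_C Spec 𝒪_{C,c}. Define
$$L_c=\{\beta\in F:\ \beta\,\partial_y(R_c)\subset R_c\}.$$
Taking exponentials and logarithms shows that y ↦ y+β preserves R_c exactly when β ∈ L_c.

If h ∈ R_c has degree j and leading coefficient a, then applying (β∂_y)ʲ gives aβʲ ∈ 𝒪_{C,c} for all β ∈ L_c. So L_c ≠ F. Also L_c ≠ 0 by finite generation, and L_c = 𝒪_{C,c} for almost all c. The L_c are therefore the stalks of a line bundle L.

The same calculation shows that the leading coefficient of a regular function of degree j on X is a section of L^{−j}. If deg L ≥ 0, the regular functions of degree at most j would span at most j+1 dimensions. This is impossible, since 𝒪(X) contains two algebraically independent functions. Hence
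$$\deg L<0,\qquad h^1(L)=g-1-\deg L\ge g. \tag{5}$$

We also need the following fact.

(∗) *If c ∈ Σ and y ↦ αy+β preserves R_c, with α ∈ ℂ^× and β ∈ F, then α is a root of unity.*

Otherwise, translate y so that β = 0. The powers of α are distinct, so R_c is graded by degree in y, with degree zero part 𝒪_{C,c}. Both rings are regular. Hence the ideal I of elements of positive degree has I/I² free of rank one. By graded Nakayama, R_c is a polynomial ring in one variable over 𝒪_{C,c}. This contradicts c ∈ Σ.

**Step 3: regluing.**

Choose a smooth completion V of X with simple normal crossing boundary D, on which f extends to a ℙ¹-fibration. The boundary has one horizontal component, a section H. After contracting the vertical (−1)-curves in D, all its other components have self-intersection at most −2, because f is surjective.

Fix c₀ ∈ C and a finite-dimensional subspace Ψ ⊂ F. Over a small punctured Zariski neighbourhood of c₀, V is a product with fibre coordinate y, and the elements of Ψ are regular. For q = (λ,ψ) ∈ ℂ^××Ψ, reglue V there by y ↦ λy+ψ. This gives a proper flat family of pairs (V_q,D_q) with complements X_q.

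The boundary D supports an ample divisor, and ampleness is an open condition. So X_q is affine for q in a Zariski neighbourhood Ω of (1,0).

All X_q have the same base and the same sheaf L. For a nonzero rational 1-form ω on C, they also have the same divisor of ω∧dy. By Lemmas 1 and 2, X_q×𝔸² ≅ X×𝔸² for q ∈ Ω. Assumption (2) gives X_q ≅ X.

**Step 4: the X_q, for q ∈ Ω, fall into countably many isomorphism classes over C.**

Use isomorphisms X_q ≅ X to transport their fibrations to morphisms f_q: X → C. Two of these with the same fibres differ by an automorphism of C preserving Σ and the class of L. There are finitely many such automorphisms, since deg L ≠ 0 and either g ≥ 1 or |Σ| ≥ 3. If g ≥ 1, all f_q have the same fibres, and we are done.

Suppose g = 0. The fibre of V over a point of Σ is reducible. It contains a component of D, because X contains no complete curve. As D is connected, H meets at least three other components of D.

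We claim that every isomorphism X ≅ X_q extends to V ≅ V_q. Take a minimal resolution V ← W → V_q. If W → V_q is not an isomorphism, it contracts a boundary (−1)-curve that meets at most two other boundary components. By minimality, this curve is the proper transform of a component of D. It cannot come from H, which has at least three neighbours. It cannot come from another component, whose self-intersection is at most −2. Hence W = V_q, and by symmetry W = V.

So each f_q extends to V. Its fibres are determined by their class in the countable group Pic V. This proves Step 4.

**Step 5: conclusion.**

An isomorphism X_q ≅ X_{q′} over C has the form y ↦ αy+β. Multiplication by α preserves every L_c, so α ∈ ℂ^×.

*Suppose |Σ| ≥ 2.* Take c₀ ∈ Σ and Ψ = 0. Apply (∗) at c₀ and at a second point of Σ. It shows that X_{(λ,0)} ≅ X_{(λ′,0)} over C only if λ/λ′ is a root of unity. There are then uncountably many classes, contradicting Step 4.

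So |Σ| ≤ 1 and g ≥ 1. Take c₀ ∉ Σ and λ = 1. Choose Ψ mapping isomorphically onto
$$H^1(C,L)=F\big/\big(L_{c_0}+\Gamma(C\setminus\{c_0\},L)\big),$$
which is nonzero by (5). An isomorphism X_{(1,ψ)} ≅ X_{(1,ψ′)} over C with α = 1 forces ψ = ψ′. Consequently, for given ψ and α, there is at most one possible ψ′.

*Suppose |Σ| = 1.* By (∗), α is a root of unity. Each class is therefore countable, again contradicting Step 4.

Hence Σ is empty, and X is an L-torsor. The classes of the torsors X_{(1,ψ)} with (1,ψ) ∈ Ω fill a nonempty Zariski open subset of H¹(C,L). Torsors that are isomorphic as schemes over C have proportional classes. By Step 4, countably many lines cover this open subset, so h¹(L) = 1.

Now (5) gives g = 1 and deg L = −1. As shown above, this means X ≅ Sym²(C∖{o}). ∎
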